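% Claude. Autonomous unpublished manuscript
\magnification\magstep1
\baselineskip=18pt
\def\R{{\bf R}}
\def\e{\epsilon}
\def\o{\omega}
\def\n{\noindent}
\def\SS{{\cal S}}
\def\F{{\cal F}}
\def\Re{{\rm Re}\,}
\def\qed{\hfill{\vrule height7pt width7pt depth0pt}\par\bigskip}

\centerline{\bf The failure of interpolation for the Hardy spaces}
\centerline{\bf of symmetric domains of tube type}
\vskip12pt

{\bf Abstract} Let $D$ be a bounded symmetric domain of tube type other than a polydisc, for instance the unit ball of the $2\times2$ matrices. We show that $H^p(D)$ is never an interpolation space between $H^{p_0}(D)$ and $H^{p_1}(D)$, whatever $1\le p_0<p<p_1\le\infty$. In fact, for an operator bounded on $H^1$ and on $H^\infty$, the exponents $p$ for which it is bounded on $H^p$ can form an arbitrary $F_\sigma$ subset of $]1,\infty[$. The same holds for the spaces of $L_p$-functions with spectrum in a convex set with curved boundary.

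\vskip12pt
Let us fix some terminology, for which we refer to [4]. Given a compatible couple of Banach spaces, $K_t(x;A_0,A_1)$ denotes the infimum of $\|x_0\|_{A_0}+t\|x_1\|_{A_1}$ over all decompositions $x=x_0+x_1$. The space $(A_0,A_1)_{\theta,\infty}$ is normed by $\sup_t t^{-\theta}K_t$. It contains the real interpolation spaces $(A_0,A_1)_{\theta,q}$ and the complex one $(A_0,A_1)_\theta$. A couple of subspaces of $A_0$ and $A_1$ is called $K$-closed if its $K_t$-functional is equivalent, uniformly in $t$, to that of $(A_0,A_1)$.

By a theorem of Jones [11], the Hardy spaces of the disc interpolate just as the $L_p$-spaces do, including the exponents $1$ and $\infty$. Pisier [15,16] explained how the complex case follows from the real one. He noted at the end of [15] that suitable real interpolation results in several complex variables would have the same consequence, but that they were lacking. Some have been found since. Bourgain [6] obtained $K$-closedness for the ranges of Calder\'on-Zygmund projections, such as the Szeg\H o projection of the Euclidean ball. Xu [18] treated the polydisc for finite exponents, and Kislyakov and Xu [14] the bidisc up to $p=\infty$. In infinitely many variables interpolation fails [2], and Andersson [1] has recently constructed operators on $H^p({\bf T}^\infty)$ which are bounded for a prescribed closed set of exponents.

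As far as we know, the question has remained open for the other classical domains, even for finite exponents. On the Lie balls the Szeg\H o projection is known to be unbounded for $p\ne2$ (see [3,10]). This decides nothing by itself, as the disc shows for $p=1$ and $p=\infty$. We will prove that, for all the domains of tube type except the polydisc, nothing at all remains of the Riesz-Thorin theorem. We work first on $\R^n$.

Let $C\subset\R^n$ be a closed convex set with non-empty interior. The spectrum of a function is the support of its Fourier transform, normalized so that $e^{i\xi\cdot x}$ has spectrum $\{\xi\}$. For $1\le p\le\infty$, let $H^p_C$ be the subspace of $L_p(\R^n)$ formed by the functions with spectrum in $C$. If $C$ is a cone containing no line, this is the Hardy space of the tube over the dual cone (cf.~[17]). If $C$ is bounded it is a Paley-Wiener space. Let $\SS_C$ be the set of Schwartz functions with compact spectrum in the interior of $C$. It is dense in $H^p_C$ for $p<\infty$ (contract the spectrum towards an interior point and regularize).

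A boundary point $\xi$ is called smooth if $C$ has only one supporting hyperplane at $\xi$. An inner normal at $\xi$ is a vector $v\ne0$ such that $(\xi'-\xi)\cdot v\ge0$ for all $\xi'\in C$. We say that $C$ is {\it curved} if the set of unit inner normals at smooth points contains a non-constant continuous path. This is the case as soon as the boundary has a connected open piece of class $C^1$ which is not flat, so that balls and light cones are curved.

Let $T$ be an operator on $H^1+H^\infty$ which maps each of these two spaces boundedly into itself. We denote by $E(T)$ the set of all $1<p<\infty$ such that
$$\sup\{\|Tf\|_p/\|f\|_p,\ f\in H^1\cap H^\infty,\ f\ne0\}<\infty.$$
This supremum is lower semicontinuous in $p$, hence $E(T)$ is an $F_\sigma$ set. There is no other restriction.

\proclaim Theorem 1. Let $C$ be curved and let $A$ be any $F_\sigma$ subset of $]1,\infty[$, possibly empty. Then there is an operator $T$, bounded on $H^1_C$ and on $H^\infty_C$, such that $E(T)=A$. It is the sum of a series of rank one operators $f\to(\int f\Phi_\nu)h_\nu$, with $\Phi_\nu\in L_1\cap L_\infty$ and $h_\nu\in\SS_C$, which converges absolutely in the operator norm of $H^p_C$ for every $p\in A\cup\{1,\infty\}$.

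The proof combines two known ideas. The first is that of Fefferman [10]: near a smooth boundary point $C$ looks like a half-space, and the normal directions can be packed into a Besicovitch set. The second comes from Cwikel, McCarthy and Wolff [8] (see also [13]): weighted Hardy spaces in one variable fail to interpolate when the logarithm of the ratio of the weights is not in $BMO$. Our weight will be the number of overlapping strips in the Besicovitch set. A differential operator, applied at a point where the associated outer function varies rapidly, will give a linear form whose norm is an arbitrary function of $p$.

We use the following explicit strips (cf.~[12]; the last estimate below is C\'ordoba's argument [7]). Let $k\ge7$ be an integer, $N=2^k$ and $\lambda=\log k$. For $j\in\{0,1\}^k$ let
$$y_j(s)=\sum_{l=1}^k2^{-l}j_l\,(s-l/k),\qquad S_j=\{(s,y)\in\R^2,\ y_j(s)<y<y_j(s)+1/N\}.$$
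The slopes $\sigma_j$ of these strips are the numbers $0,1/N,\dots,1-1/N$. Let $B$ be the part of $\bigcup S_j$ where $0\le s\le1/2$, and let
$$m=\sum_j1_{S_j}+k1_B.$$

\proclaim Lemma 2. The strips $S_j$ are disjoint in the region $s\ge2$. Moreover $\int m(s,y)\,dy\le4$ for all $s$, and $\int\!\!\int m(s,y)^2(1+s^2)^{-1}ds\,dy\le10k$.

\n{\bf Proof:} Assume that $j$ and $j'$ first differ at the place $l$, with $j_l=1$. For $s\ge2$ we have
$$y_j(s)-y_{j'}(s)\ge(s-l/k)\Big(2^{-l}-\sum_{l<l'\le k}2^{-l'}\Big)\ge1/N,$$
whence the first assertion. Now let $0\le s\le1/2$, and choose $l_0\le k/2+1$ so that $(l_0-1)/k\le s<l_0/k$. The terms of $y_j(s)$ with $l\ge l_0$ are $\le0$, and their moduli add up to at most
$$\sum_{l\ge l_0}2^{-l}(l-l_0+1)/k=4\cdot2^{-l_0}/k.$$
There are $2^{l_0-1}$ choices for the preceding digits. Hence the section of $B$ at $s$ has length at most $2/k+2^{-k/2}\le3/k$, which gives the second assertion. Finally, for $j\ne j'$ the area of $S_j\cap S_{j'}$ is $N^{-2}|\sigma_j-\sigma_{j'}|^{-1}$, so these areas add up to at most $2(1+k)$. The double integral is therefore at most $2\pi+4(1+k)+2k^2|B|\le10k$.\qed

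The lines which fill the strips are indexed by $X=\{0,1\}^k\times]0,1/N[$. The product of counting measure and Lebesgue measure is a probability on $X$. For $\o=(j,b)\in X$ we put $m_\o(s)=m(s,y_j(s)+b)$. Then
$$1\le m_\o\le N+k,\qquad m_\o\ge k\ \hbox{ on }[0,1/2],\qquad m_\o=1\ \hbox{ on }[2,\infty[.\leqno(1)$$
We write $H^q(\R)$ for the Hardy space of the upper half-plane, and $\rho(s)=(1+|s|)^{-n-1}$. The letter $c$ stands for positive constants depending only on $n$, and $c_Q$ for constants which may also depend on the polynomial $Q$. Neither depends on $k$.

\proclaim Lemma 3. Let $Q$ be a real polynomial, non-negative on $[-1/2,1/2]$. There are a number $0\le\beta\le\lambda$, a set $X_1\subset X$ of measure at least $1/4$, and linear forms $\ell_\o$ ($\o\in X_1$) on the functions analytic in the upper half-plane, with the following properties. For every $|\tau|\le1/2$ there is a function $\phi_{\o,\tau}$ such that, for all $1\le q\le\infty$ and all $f\in H^q(\R)$,
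$$\ell_\o(f)=e^{\tau\beta}\int f\phi_{\o,\tau}\,ds,\qquad|\phi_{\o,\tau}|\le\big(cQ(\tau)+c_Q/\lambda\big)\,m_\o^{-\tau}\rho,\leqno(2)$$
and there is a function $f_{\o,\tau}\in H^1(\R)$ such that
$$\Re\ell_\o(f_{\o,\tau})\ge e^{\tau\beta}\big(Q(\tau)-c_Q/\lambda\big),\qquad|f_{\o,\tau}|\le c\,m_\o^{\tau}\rho.\leqno(3)$$
Both functions are measurable in $(\o,s)$.

\n{\bf Proof:} By Lemma 2, the mean over $X$ of $\int m_\o(1+s^2)^{-1}ds$ is at most $10k$. Hence this integral is at most $20k$ on a set $X_0$ of measure at least $1/2$. Let
$$g_\o(z)={i\over\pi}\int\Big({1\over z-s}+{s\over1+s^2}\Big)\log m_\o(s)\,ds.$$
The real part $u_\o$ of $g_\o$ is the Poisson integral of $\log m_\o\ge0$. Thus $e^{\tau g_\o}$ and its inverse are bounded, and $|e^{\tau g_\o}|=m_\o^\tau$ on $\R$. Since distinct strips have distinct slopes, $g_\o(z)$ and its derivatives are continuous in $(\o,z)$.

Let $\o\in X_0$. Jensen's inequality gives $u_\o(i)\le\log(20k/\pi)\le2\lambda$. Consequently, on the segment $I=[1/4,3]+i/40$ we have
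$$|g_\o^{(l)}|\le c_l\lambda\qquad(l\ge1),\leqno(4)$$
with $c_l$ depending only on $l$. By (1), and since $1+s^2\le5(s-3)^2$ for $s\le2$, the values of $u_\o$ at the two ends of $I$ satisfy
$$u_\o\Big({1\over4}+{i\over40}\Big)\ge{2\lambda\over\pi}\arctan10\ge{3\lambda\over4},\qquad u_\o\Big(3+{i\over40}\Big)\le{5\over40}u_\o(i)\le{\lambda\over4}.$$
The part of $I$ where $|g_\o'|<\lambda/12$ is mapped by $u_\o$ onto a set of length at most $\lambda/4$. So at least half of the numbers $\beta\in[\lambda/4,3\lambda/4]$, in the sense of measure, are values of $u_\o$ at a point of $I$ where $|g_\o'|\ge\lambda/12$. By Fubini's theorem, one and the same $\beta$ has this property for all $\o$ in a set $X_1\subset X_0$ of measure at least $1/4$. For $\o\in X_1$, let $z_\o$ be the leftmost such point. It depends measurably on $\o$. We put $\gamma_\o=g_\o'(z_\o)$ and
$$\ell_\o(f)=\Big[Q\Big({1\over\gamma_\o}{d\over dz}\Big)f\Big](z_\o).$$

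Write $f=e^{\tau g_\o}h$. Then $e^{-\tau g_\o}f^{(l)}$ is equal to $(\tau g_\o')^lh$, plus terms each of which is a derivative of $h$ (possibly of order $0$) multiplied by at most $l-1$ derivatives of $g_\o$. Using (4) and $|\gamma_\o|\ge\lambda/12$, we find
$$\ell_\o(f)=e^{\tau g_\o(z_\o)}\Big(Q(\tau)h(z_\o)+\sum_{l\le\deg Q}a_lh^{(l)}(z_\o)\Big),\qquad|a_l|\le c_Q/\lambda,\leqno(5)$$
where the $a_l$ do not depend on $f$. Note that $|e^{\tau g_\o(z_\o)}|=e^{\tau\beta}$. If $f\in H^q(\R)$, then $h\in H^q(\R)$ and
$$h(z)={1\over2\pi i}\int h(s)\Big({z+i\over s+i}\Big)^n{ds\over s-z}.$$
This kernel and each of its derivatives in $z$ are $O(\rho(s))$, uniformly for $z\in I$. Substituting in (5), with $h=e^{-\tau g_\o}f$, we obtain (2). For (3) we apply (5) to
$$h(z)=e^{\tau\beta-\tau g_\o(z_\o)}\Big({z_\o+i\over z+i}\Big)^{n+1}$$
and we set $f_{\o,\tau}=e^{\tau g_\o}h$.\qed

We come to the main step. Recall that the norm of a linear form on $L_p$ is a log-convex function of $1/p$. On $H^p_C$ it can be almost anything. We denote by $p'$ the exponent conjugate to $p$.

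\proclaim Proposition 4. Let $C$ be curved. There are constants $M_p$ ($1<p<\infty$), depending only on $n$ and $p$, with the following property. Let $J\subset]1,\infty[$ be a compact interval, let $\varphi:[1,\infty]\to[0,1]$ be continuous and zero outside $J$, and let $\e>0$. Then for every large enough $V$ there are a function $\Phi\in L_1\cap L_\infty$ and a finite set $\F\subset\SS_C\setminus\{0\}$ such that the form $\Lambda(f)=\int f\Phi$ satisfies
$$\forall p\in J\cup\{1,\infty\}\quad\forall f\in H^p_C\qquad|\Lambda(f)|\le\big(M_p\varphi(p)+\e\big)V^{-1/p}\|f\|_p\leqno(6)$$
(with $M_p\varphi(p)=0$ if $p=1$ or $\infty$), and such that whenever $\varphi(p)\ge1/2$ there is an $f\in\F$ with
$$|\Lambda(f)|\ge M_p^{-1}V^{-1/p}\|f\|_p.\leqno(7)$$

\n{\bf Proof:} A linear change of variables only multiplies $V$ by a constant. Take a short piece of the given path of normals, with distinct end points. In suitable coordinates, and after normalization, these normals have the form $(1,\sigma,v')$ with $v'\in[-1,1]^{n-2}$. We may also arrange that $\sigma$ takes the values $0$ and $1$, hence all the values in between. We write $x=(s,y,x')$, the last variable being absent if $n=2$.

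Throughout, $\tau=1/p-1/2$. Let $Q$ be a Bernstein polynomial on $[-1/2,1/2]$ of the function $\tau\to\varphi(p)$. Thus $Q\ge0$ on this interval and $Q(\pm1/2)=0$. We take its degree so large that $|Q(\tau)-\varphi(p)|\le\e_1$, where $\e_1\le1/6$ is small in terms of $\e$ and $J$. We then take $k$ large. We write $o(1)$ for quantities which tend to $0$ as $k\to\infty$, uniformly in $p\in J\cup\{\infty\}$ and in the choices made after $k$.

For each $j$ we choose a smooth point $\xi_j$ with inner normal $v_j=(1,\sigma_j,v_j')$, and we let $\Pi_j=\{\xi,\ \xi\cdot v_j\ge0\}$. The sets $R(C-\xi_j)$ increase with $R$ and lie in $\Pi_j$. Since $\xi_j$ is smooth, their interiors cover the interior of $\Pi_j$.

We transfer the functions of Lemma 3 to lines of direction $v_j$. Every point of $\R^n$ can be written
$$x=(s,\ y_j(s)+b,\ x_0'+sv_j'),$$
and this change of variables has Jacobian $1$. If $\o=(j,b)\in X_1$ and $x_0'\in[0,1]^{n-2}$, we put $\phi_{j,\tau}(x)=\phi_{\o,\tau}(s)$ and $f_{j,\tau}(x)=f_{\o,\tau}(s)$. Elsewhere both functions are zero. They belong to $L_1\cap L_\infty$, and $f_{j,\tau}$ has its spectrum in $\Pi_j$.

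If $f\in H^q_{\Pi_j}$, its restriction to almost every line of direction $v_j$ is in $H^q(\R)$. (Convolve along $v_j$ with countably many Schwartz functions of negative spectrum.) By (2), for such an $f$ the number
$$\Lambda_j(f)=e^{\tau\beta}\int f\phi_{j,\tau}\,dx$$
{\it does not depend on} $\tau$, since it is the integral of the $\ell_\o$ of these restrictions.

Let $\psi(x)=\rho(s)$ if $m(s,y)\ge1$ and $\|x'\|_\infty\le1+|s|$, and let $\psi(x)=0$ otherwise. Put $\kappa(\tau)=cQ(\tau)+c_Q/\lambda$, as in (2). At a given point at most $m$ indices $j$ contribute, so that
$$\Big(\sum_j|\phi_{j,\tau}|^2\Big)^{1/2}\le\kappa(\tau)\,m^{1/p'}\psi,\qquad\Big(\sum_j|f_{j,\tau}|^2\Big)^{1/2}\le c\,m^{1/p}\psi.\leqno(8)$$
By Lemma 2 we have $\int m\psi\le c$. Since $\psi\le1$, this gives
$$\|\psi\|_q\le\|m^{1/q}\psi\|_q\le c\qquad(1\le q\le\infty).\leqno(9)$$

Suppose that $\varphi(p)\ge1/2$. Then $Q(\tau)\ge1/3$, and for $k$ large (3) gives $\Re\sum_j\Lambda_j(f_{j,\tau})\ge e^{\tau\beta}/16$. By (8), (9) and density, we can find $f_j\in\SS_{\Pi_j}$ with
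$$\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p<c,\qquad\Re\sum_j\Lambda_j(f_j)>e^{\tau\beta}/20.\leqno(10)$$
These inequalities persist for nearby exponents. By compactness, finitely many families $(f_j)$ serve for all $p$ with $\varphi(p)\ge1/2$. We fix such families.

For $R>0$ and for each of the $2^N$ choices of signs $\alpha=(\alpha_j)$, let
$$\Phi_{\alpha,\tau}=\sum_j\alpha_je^{-iR\xi_j\cdot x}\phi_{j,\tau},\qquad F_\alpha=\sum_j\alpha_je^{iR\xi_j\cdot x}f_j.$$
For all large $R$, each $F_\alpha$ belongs to $\SS_{RC}$. All these functions are dominated by one function $\Psi\in L_1\cap L_\infty$, which tends to $0$ at infinity and does not depend on $R$, $\tau$ or $\alpha$.

One choice of signs might not suit all exponents, so we use all of them, at different places. Let $\eta=4^{-N}k^{-2}$. If the points $a_\alpha\in\R^n$ are far enough apart, then for all $1\le q\le\infty$, all functions with $|G_\alpha|\le\Psi$, and all $\alpha\ne\alpha'$,
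$$\Big\|\sum_\alpha G_\alpha(\cdot-a_\alpha)\Big\|_q\le\Big(\sum_\alpha\|G_\alpha\|_q^q\Big)^{1/q}+\eta,\qquad\int\Psi(x+a_\alpha-a_{\alpha'})\Psi(x)\,dx\le\eta.\leqno(11)$$
Indeed, $\Psi$ is as small as we like in $L_1\cap L_\infty$ outside a large ball, and the translates of this ball can be made disjoint. We fix such points and define, for $F\in H^q_{RC}$,
$$\Lambda^0(F)=e^{\tau\beta}\sum_\alpha\int F(x+a_\alpha)\Phi_{\alpha,\tau}(x)\,dx.$$
Since $e^{-iR\xi_j\cdot x}F(x+a_\alpha)$ has its spectrum in $\Pi_j$, this again does not depend on $\tau$. Put $\Gamma_p=e^{\tau\beta}2^{N/p'}$. For $F\in H^p_{RC}$ we use the value $\tau=1/p-1/2$. Then H\"older's inequality, (11), Khintchine's inequality in $L_{p'}$, (8) and (9) yield
$$|\Lambda^0(F)|\le\Gamma_p\big(c\sqrt{p'}\,Q(\tau)+o(1)\big)\|F\|_p\qquad(p\in J\cup\{\infty\}).\leqno(12)$$

For $p=1$ Khintchine's inequality is not available and we must correct $\Lambda^0$. Let $\kappa=\kappa(1/2)=c_Q/\lambda$, which we may assume to be at most $1$. Let $\Theta_\alpha$ be equal to $\Phi_{\alpha,1/2}$ where $|\Phi_{\alpha,1/2}|>3\kappa\sqrt\lambda$, and to $0$ elsewhere. By (8), the square function of $(\phi_{j,1/2})$ is at most $\kappa\psi$. Hence, by the subgaussian bound for sums of signs, at each $x$ the proportion of the $\alpha$ with $\Theta_\alpha(x)\ne0$ is at most $4e^{-9\lambda/2}$. By the Cauchy-Schwarz and Khintchine inequalities, for $1\le q<\infty$,
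$$2^{-N}\sum_\alpha|\Theta_\alpha(x)|^q\le2e^{-2\lambda}\big(\sqrt{2q}\,\psi(x)\big)^q.$$
Let $\Lambda^1(F)=e^{\beta/2}\sum_\alpha\int F(x+a_\alpha)\Theta_\alpha(x)\,dx$. We take $q=p'$ above and observe that $e^{\beta/2}=e^{\tau\beta}e^{\beta/p'}\le e^{\tau\beta}k^{1/p'}$. With (9) and (11) this gives, for $p\in J\cup\{\infty\}$,
$$|\Lambda^1(F)|\le\Gamma_p\big(c\sqrt{p'}\,k^{-1/p'}+k\eta\big)\|F\|_p=o(1)\,\Gamma_p\|F\|_p.\leqno(13)$$
So $\Lambda^0-\Lambda^1$ still satisfies (12). Moreover it is given by integration against
$$e^{\beta/2}\sum_\alpha(\Phi_{\alpha,1/2}-\Theta_\alpha)(\cdot-a_\alpha).$$
This function is integrable, and by (11) its supremum is at most $e^{\beta/2}(3c_Q/\sqrt\lambda+\eta)=o(1)\,\Gamma_1$.

We turn to the lower bound. Let $\varphi(p)\ge1/2$, let $(f_j)$ be one of our families satisfying (10), and let $F=\sum_\alpha F_\alpha(\cdot-a_\alpha)\in\SS_{RC}$. By (10), (11) and Khintchine's inequality, $\|F\|_p\le c\sqrt p\,2^{N/p}$. Expand $\Lambda^0(F)$ as a double sum over $\alpha$ and $\alpha'$. By the orthogonality of the signs, the terms with $\alpha=\alpha'$ add up to $2^N\sum_j\Lambda_j(f_j)$. By (11), the others contribute at most $4^N\eta e^{\tau\beta}$ in modulus. Hence $|\Lambda^0(F)|\ge2^Ne^{\tau\beta}/40$, and in particular $F\ne0$. Together with (13), this gives for $k$ large
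$$|(\Lambda^0-\Lambda^1)(F)|\ge(c\sqrt p)^{-1}\,\Gamma_p\|F\|_p.$$

Finally, $\Gamma_p=2^Ne^{-\beta/2}(2^Ne^{-\beta})^{-1/p}$, and $f\to f(R\,\cdot)$ maps $H^p_C$ onto $H^p_{RC}$. We set
$$\Lambda(f)=2^{-N}e^{\beta/2}(\Lambda^0-\Lambda^1)\big(f(R\,\cdot)\big),\qquad V=2^Ne^{-\beta}R^n,$$
and we take for $\F$ the functions $F(\cdot/R)$. Then (6) and (7) hold with $M_p=c(\sqrt p+\sqrt{p'})$, provided $\e_1$ is small and $k$ is large. All large values of $R$ are allowed, hence all large values of $V$.\qed

\n{\bf Proof of Theorem 1:} Write $A$ as the union of an increasing sequence of compact sets $A_l$, $l\ge1$. On the open set $]1,\infty[\setminus A_l$, choose a countable partition of unity $(\varphi_{l,i})_i$ by compactly supported continuous functions, at most two of which are non-zero at any point. (Use piecewise affine functions on each component.) We extend them by zero. Enumerate the pairs $(l,i)$ by $\nu=1,2,\dots$, and write $l_\nu$ and $\varphi_\nu$ accordingly.

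Let $J_\nu\subset]1,\infty[$ be a compact interval containing $[1+1/\nu,\nu+1]$ and the support of $\varphi_\nu$. Choose pairwise disjoint balls in the interior of $C$, with centres $\zeta_\nu$. We apply Proposition 4 to $J_\nu$, $\varphi_\nu$ and $\e=2^{-\nu}/l_\nu$, with $V_\nu^{-1/n}$ smaller than the radius of the $\nu$-th ball. This produces $\Lambda_\nu$ and $\F_\nu$.

Fix a Schwartz function $h\ne0$ with spectrum in the unit ball, and let $h_\nu(x)=e^{i\zeta_\nu\cdot x}h(V_\nu^{-1/n}x)$. The $h_\nu$ belong to $\SS_C$, have disjoint spectra, and satisfy $\|h_\nu\|_p=V_\nu^{1/p}\|h\|_p$. We define
$$Tf=\sum_\nu l_\nu\,\Lambda_\nu(f)\,h_\nu.\leqno(14)$$
Each term is bounded on every $H^p_C$. By (6), if $p\in J_\nu\cup\{1,\infty\}$ the $\nu$-th term has norm at most $\|h\|_p(l_\nu M_p\varphi_\nu(p)+2^{-\nu})$. For a given $p$ this applies to all but finitely many $\nu$. If $p\in A_{l_0}$ then $\sum_\nu l_\nu\varphi_\nu(p)\le\sum_{l<l_0}l$. So the series converges absolutely for $p\in A\cup\{1,\infty\}$.

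Now let $1<p<\infty$ with $p\notin A$. For every $l$ there is a $\nu$ with $l_\nu=l$ and $\varphi_\nu(p)\ge1/2$. Let $f\in\F_\nu$ satisfy (7). Since the $h_\nu$ are orthogonal,
$$l\,|\Lambda_\nu(f)|\,V_\nu\|h\|_2^2=\Big|\int Tf\ \overline{h_\nu}\Big|\le\|Tf\|_p\,V_\nu^{1/p'}\|h\|_{p'},$$
whence
$$\|Tf\|_p\ge l\,M_p^{-1}\|h\|_2^2\,\|h\|_{p'}^{-1}\,\|f\|_p.\leqno(15)$$
Since $l$ is arbitrary, $p\notin E(T)$.\qed

We now pass to bounded domains. Let $D$ be a bounded symmetric domain in its standard convex realization, and let $\Sigma$ be its Shilov boundary, with the probability invariant under the linear automorphisms. Then $H^p(D)$ is the closure of the polynomials in $L_p(\Sigma)$ (the weak$^*$ closure if $p=\infty$). The irreducible domains of tube type, apart from the disc, are the following: the unit balls of the $r\times r$ matrices, of the symmetric $r\times r$ matrices and of the antisymmetric $2r\times2r$ matrices ($r\ge2$), the Lie balls of dimension at least $3$, and one exceptional domain. The smallest of them is a domain in ${\bf C}^3$.

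\proclaim Theorem 5. Let $D$ be a bounded symmetric domain having an irreducible factor of tube type other than the disc. Then for every $F_\sigma$ set $A\subset]1,\infty[$ there is an operator $T$, bounded on $H^1(D)$ and on $H^\infty(D)$, such that $E(T)=A$.

\n{\bf Proof:} If $D=D_1\times D_2$, integration over the Shilov boundary of $D_2$ is a contractive projection from $H^p(D)$ onto $H^p(D_1)$ for all $p$. So we may assume $D$ irreducible.

We use the following facts from [9], Chapters III, IV and X. To $D$ corresponds a simple Euclidean Jordan algebra structure on $\R^n$, of rank $r\ge2$, with unit $e$ and determinant $\Delta$. Its cone of squares $C$ is self-dual. The primitive idempotents form a connected manifold with more than one point. If $e_1$ is one of them, the elements of $C$ orthogonal to $e-e_1$ are the non-negative multiples of $e_1$. On the closed tube $\R^n+iC$ we have $|\Delta(z+ie)|\ge1$. The Cayley transform $z\to(z-ie)(z+ie)^{-1}$ maps the open tube biholomorphically onto $D$, and maps $\R^n$ diffeomorphically onto a subset of full measure of $\Sigma$. The invariant measure becomes a multiple of $w(x)\,dx$, where $w(x)=|\Delta(x+ie)|^{-2n/r}$.

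In particular $e-e_1$ is a smooth point of $C$ with inner normal $e_1$, so $C$ is curved. We view $H^p(D)$ as a subspace of $L_p(w\,dx)$, with norm $\|\ \|_{p,w}$. The polynomial $P(z)=\Delta(e-iz)^{2n}$ satisfies $P(0)=1$ and $|P|\ge1$ on the closed tube, and $|P|^{-1}\le w\le1$ on $\R^n$. We claim that
$$\forall f\in H^p(D)\qquad f/P\in H^p_C\quad\hbox{and}\quad\|f/P\|_p\le\|f\|_{p,w}.\leqno(16)$$
The inequality is clear. If $f$ is a polynomial on $D$, then $f/P$ is bounded and holomorphic on the tube and continuous up to the boundary, so its spectrum lies in $C$. The general case follows by density.

In the other direction, if $g\in\SS_C$ then $Pg\in\SS_C$. Hence $Pg$ extends to a bounded holomorphic function on the tube, continuous up to the boundary, and so $Pg\in H^\infty(D)$. Moreover $P(\delta\,\cdot)g$ tends to $g$ in $L_1\cap L_\infty$ as $\delta\to0$. Therefore, for $\delta$ small, the function $g_\delta=g(\cdot/\delta)$ satisfies
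$$\|Pg_\delta\|_{p,w}\le2\|g_\delta\|_p\qquad\hbox{for all }1\le p\le\infty.\leqno(17)$$

We now return to the proof of Theorem 1. Since $C$ is a cone, we may replace $h_\nu$ and the elements of $\F_\nu$ by their dilates $g_{\delta_\nu}$, the form $\Lambda_\nu$ by $g\to\Lambda_\nu(g(\delta_\nu\,\cdot))$, and $V_\nu$ by $\delta_\nu^nV_\nu$. This preserves (6), (7) and the formula for $\|h_\nu\|_p$. We choose the $\delta_\nu$ inductively, so small that (17) holds for these finitely many functions and that the spectra of the $h_\nu$ remain disjoint. The operator $T_0$ defined by (14) then still satisfies (15). Let
$$Tf=P\,T_0(f/P)=\sum_\nu l_\nu\,\Lambda_\nu(f/P)\,Ph_\nu.$$
By (16) and (17), this series converges absolutely in the operator norm of $H^p(D)$ for $p\in A\cup\{1,\infty\}$. If $g\in\F_\nu$ and $f=Pg$, we have $\|Tf\|_{p,w}\ge\|T_0g\|_p$ and $\|f\|_{p,w}\le2\|g\|_p$. So (15) shows that no other $p$ belongs to $E(T)$.\qed

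\proclaim Corollary 6. In the situation of Theorem 1 or of Theorem 5, let $1\le p_0<p<p_1\le\infty$ and $1/p=(1-\theta)/p_0+\theta/p_1$. Then $H^p$ is not an interpolation space between $H^{p_0}$ and $H^{p_1}$. More precisely,
$$\sup\Big\{{K_t(f;H^{p_0},H^{p_1})\over t^\theta\|f\|_p},\ t>0,\ f\in H^1\cap H^\infty,\ f\ne0\Big\}=\infty.\leqno(18)$$
In particular $(H^{p_0},H^{p_1})$ is not $K$-closed in $(L_{p_0},L_{p_1})$, and $H^p$ coincides neither with $(H^{p_0},H^{p_1})_{\theta,p}$ nor with $(H^{p_0},H^{p_1})_\theta$.

\n{\bf Proof:} For the first assertion take $A=]1,\infty[\setminus\{p\}$. The series defining $T$ then converges on both $H^{p_0}$ and $H^{p_1}$.

For (18), apply Proposition 4 with $\varphi(p)=1$ and $\varphi(p_0)=\varphi(p_1)=0$, and with $J$ large enough. Let $t=V^{1/p_0-1/p_1}$. By (6) we have $|\Lambda(f)|\le\e V^{-1/p_0}K_t(f;H^{p_0}_C,H^{p_1}_C)$. So (7) gives an $f\in\SS_C\setminus\{0\}$ with
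$$K_t(f;H^{p_0}_C,H^{p_1}_C)\ge(\e M_p)^{-1}\,t^\theta\|f\|_p,$$
and $\e$ is arbitrary. When $C$ is a cone the supremum over $t$ of the ratio in (18) is invariant under dilations of $f$, and (16) and (17) carry the conclusion over to $D$.

The last assertions follow, since $K_t(f;L_{p_0},L_{p_1})$ is dominated by $t^\theta\|f\|_p$, and since both interpolation spaces embed into $(H^{p_0},H^{p_1})_{\theta,\infty}$.\qed

In two natural classes this settles completely the question of interpolation for $1<p_0<p_1<\infty$.

\proclaim Corollary 7. Let $1<p_0<p<p_1<\infty$. If $D$ is a bounded symmetric domain of tube type, $H^p(D)$ is an interpolation space between $H^{p_0}(D)$ and $H^{p_1}(D)$ if and only if $D$ is a polydisc. If $C$ is a semialgebraic closed convex set with non-empty interior, $H^p_C$ is an interpolation space between $H^{p_0}_C$ and $H^{p_1}_C$ if and only if $C$ is a polyhedron.

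\n{\bf Proof:} For a polydisc or a polyhedron, the orthogonal projection onto $H^2$ is a finite product of one variable Riesz projections. It is bounded on $L_q$ for all $1<q<\infty$, and interpolation follows. Any other domain of tube type is covered by Corollary 6.

The boundary of a semialgebraic $C$ is a finite union of connected $C^1$ manifolds (see [5]). Those of dimension $n-1$ are open in the boundary and their union is dense in it. If the normal is non-constant on one of them, then $C$ is curved and Corollary 6 applies. Otherwise the boundary lies in finitely many supporting hyperplanes, and $C$ is a polyhedron.\qed

\n{\bf Remark 8.} If one projection mapped $L_{p_0}$ boundedly onto $H^{p_0}_C$ and $L_{p_1}$ boundedly onto $H^{p_1}_C$, the couple would be $K$-closed. Thus, when $C$ is a ball, Corollary 6 contains Fefferman's theorem [10] that the ball multiplier is unbounded on $L_p$ for $p\ne2$.

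\n{\bf Remark 9.} The proof uses in an essential way that the Shilov boundary is made of real lines along which the functions are analytic. It does not apply to the irreducible domains of rank at least $2$ which are not of tube type, and we do not know the answer for these. It also gives no information on the exponent $p=\infty$ in the polydisc, since the corresponding cone has only finitely many normals at smooth points. In particular we do not decide whether $(H^1,H^\infty)$ is $K$-closed on the tridisc.

\vfill\eject

\centerline{\bf References}\vskip6pt

\item{1.} V.Andersson, Exotic operators on the Hardy spaces of the infinite-dimensional torus. Preprint, arXiv:2609.12859.

\item{2.} F.Bayart and M.Masty\l o, Interpolation of the Hardy spaces of Dirichlet series. J. Funct. Anal. 277 (2019) 786-805.

\item{3.} D.B\'ekoll\'e and A.Bonami, Estimates for the Bergman and Szeg\H o projections in two symmetric domains of ${\bf C}^n$. Colloq. Math. 68 (1995) 81-100.

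\item{4.} J.Bergh and J.L\"ofstr\"om, Interpolation spaces, An introduction. Springer Verlag, 1976.

\item{5.} J.Bochnak, M.Coste and M.-F.Roy, Real algebraic geometry. Springer Verlag, 1998.

\item{6.} J.Bourgain, Some consequences of Pisier's approach to interpolation. Israel J. Math. 77 (1992) 165-185.

\item{7.} A.C\'ordoba, The Kakeya maximal function and the spherical summation multipliers. Amer. J. Math. 99 (1977) 1-22.

\item{8.} M.Cwikel, J.McCarthy and T.Wolff, Interpolation between weighted Hardy spaces. Proc. Amer. Math. Soc. 116 (1992) 381-388.

\item{9.} J.Faraut and A.Kor\'anyi, Analysis on symmetric cones. Oxford University Press, 1994.

\item{10.} C.Fefferman, The multiplier problem for the ball. Ann. of Math. 94 (1971) 330-336.

\item{11.} P.Jones, $L^\infty$ estimates for the $\bar\partial$-problem in a half plane. Acta Math. 150 (1983) 137-152.

\item{12.} U.Keich, On $L^p$ bounds for Kakeya maximal functions and the Minkowski dimension in $\R^2$. Bull. London Math. Soc. 31 (1999) 213-221.

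\item{13.} S.Kislyakov and Q.Xu, Interpolation of weighted and vector-valued Hardy spaces. Trans. Amer. Math. Soc. 343 (1994) 1-34.

\item{14.} S.Kislyakov and Q.Xu, Real interpolation and singular integrals. St. Petersburg Math. J. 8 (1997) 593-615.

\item{15.} G.Pisier, The $K_t$-functional for the interpolation couple $L_1(A_0),L_\infty(A_1)$. J. Approx. Theory 73 (1993) 106-117.

\item{16.} G.Pisier, Interpolation between $H^p$ spaces and non-commutative generalizations I. Pacific J. Math. 155 (1992) 341-368.

\item{17.} E.Stein and G.Weiss, Introduction to Fourier analysis on Euclidean spaces. Princeton University Press, 1971.

\item{18.} Q.Xu, Some properties of the quotient space $L^1({\bf T}^d)/H^1(D^d)$. Illinois J. Math. 37 (1993) 437-454.

\end
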